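\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cl}{\mathcal L}
\newcommand{\ce}{\mathcal E}
\newcommand{\ch}{\mathcal H}
\newcommand{\cv}{\mathcal V}
\newcommand{\ck}{\mathcal K}
\newcommand{\cq}{\mathcal Q}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

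\begin{center}
{\large\textbf{On the global solutions of a cubic wave equation\\ in negative regularity}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small\noindent\textbf{Abstract:} We prove that the Wick-renormalised defocusing cubic wave equation in dimensions two and three is almost surely globally well-posed, in time and in space, for Gaussian noises and initial data which give the linear solution a small negative Sobolev regularity. This covers fractional noises rougher than white noise on the plane, and Gaussian data strictly below $L^2$ on the three-dimensional torus. Earlier global results require either an invariant measure or an at most logarithmic divergence. The proof combines Gaussian isoperimetry with a space-time bound for finite-energy waves, which we derive from Serre's compensated integrability.}

\section{Introduction and main results}

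In \cite{deya1,deya2}, Deya built a solution theory for the quadratic wave equation driven by a space-time fractional noise, in a regime where the solution is not a function and the equation has to be renormalised. Those solutions are local, both in time and in space. The present paper is about the corresponding global problem. As a quadratic term provides no coercive energy, we work with the defocusing cubic model
\begin{equation}\label{model}
\left\{
\begin{array}{l}
\partial_t^2u-\Delta u+mu+u^3=\dot B\ ,\qquad t\geq 0\ ,\ x\in\R^d\ ,\\[2pt]
(u,\partial_tu)(0)=(\phi_0+\Psi_0,\phi_1+\Psi_1)\ .
\end{array}
\right.
\end{equation}
Here $d\in\{2,3\}$, $m\geq0$, and $\phi=(\phi_0,\phi_1)$ is deterministic. We write $\Box=\partial_t^2-\Delta$, $\cl=\Box+m$ and $\ch^s=H^s\times H^{s-1}$. The randomness is carried by $(\Psi_0,\Psi_1,\dot B)$, and all we need is an upper bound on the covariance of this triple.

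\begin{definition}\label{def:input}
Let $0<\al<\frac12$. An \emph{input of order $\al$} is a jointly Gaussian centered triple $(\Psi_0,\Psi_1,\dot B)$ of real distributions on $\R^d$, $\R^d$ and $\R^{1+d}$ such that
\begin{equation}\label{hyp}
\begin{gathered}
\EE\jb{\Psi_0,\varphi}^2\leq C\|\varphi\|^2_{H^{\al-d/2}}\ ,\qquad
\EE\jb{\Psi_1,\varphi}^2\leq C\|\varphi\|^2_{H^{\al+1-d/2}}\ ,\\
\EE\jb{\dot B,\psi}^2\leq C\int\jb{\xi}^{2-d}\jb{(\tau,\xi)}^{2\al}|\hat\psi(\tau,\xi)|^2\,d\tau d\xi
\end{gathered}
\end{equation}
for all test functions supported in a ball, with $C$ depending on the ball. An \emph{approximation} of the input is a sequence of smooth inputs $(\Psi_0^n,\Psi_1^n,\dot B^n)$, jointly Gaussian with it, which satisfy \eqref{hyp} uniformly in $n$ and converge to it in $L^2(\Omega)$ against each test function.
\end{definition}

Mollification always yields an approximation. Let $\Psi$ be the solution of $\cl\Psi=\dot B$ with data $(\Psi_0,\Psi_1)$. It has spatial regularity $-\al-\varepsilon$ for every $\varepsilon>0$, and no better in general. The main examples are as follows.

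\smallskip

\noindent(a) $d=2$, and $\dot B$ is the fractional noise of \cite{deya2}, with Hurst index $(H_0,H_1,H_2)\in(0,1)^3$. Its spectral density is $c|\tau|^{1-2H_0}|\xi_1|^{1-2H_1}|\xi_2|^{1-2H_2}$. For test functions supported in a fixed ball, this density may be replaced with its local averages, which amounts to replacing each $|\cdot|$ with $\jb{\cdot}$. So \eqref{hyp} holds as soon as $\al\geq\sum_i(\frac12-H_i)_+$. The frequency cut-offs $\dot B^n$ of \cite{deya2} form an approximation.

\noindent(b) $\dot B=\jb{\nabla}^{\al+1-d/2}\dot W$, with $\dot W$ a space-time white noise, periodic in $x$ or not.

\noindent(c) $\dot B=0$, $\Psi_0=\sum_{k\in\Z^d}g_k\jb{k}^{\al-d/2}e^{ik\cdot x}$ and $\Psi_1=\sum_{k\in\Z^d}g'_k\jb{k}^{\al+1-d/2}e^{ik\cdot x}$, with standard Gaussian coefficients which are independent apart from the reality condition.

\smallskip

The local theory of \eqref{model} is well developed. For $d=2$, see \cite{gko} for white noise and \cite{li-ren} for (b) with $\al<\frac38$. For $d=3$, see \cite{opt} for (c) with $\al<\frac14$ and \cite{owz} for (b) with $\al<\frac12$. The point where Wick renormalisation breaks down has been studied, for the quadratic equation, in \cite{deya2,oo,lllot}.

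Global results are of two kinds. Those based on an invariant Gibbs measure \cite{ot,bdny} are tied to one particular covariance. Those based on the energy stop at $\al=0$. Burq and Tzvetkov \cite{bt} treat random data in $\ch^s(\T^3)$ for $s\geq0$. Gubinelli, Koch, Oh and Tolomeo \cite{gkot} treat white noise on $\T^2$, for which $\Psi$ misses being a function by a logarithm only, and Tolomeo \cite{tolomeo} extends this to the plane. To our knowledge, no global result is available for $\al>0$ outside the Gibbs setting. We obtain one for every input of order $\al\leq10^{-3}$.

\subsection{Heuristic considerations}

Following \cite{bourgain96,dpd}, set $v=u-\Psi$. The renormalised equation reads
\begin{equation}\label{eq-v}
\cl v+v^3+3v^2\Psi^{:1:}+3v\Psi^{:2:}+\Psi^{:3:}=0\ ,\qquad (v,\partial_tv)(0)=\phi\ ,
\end{equation}
where $\Psi^{:j:}$ is the $j$-th Wick power of $\Psi$. Let us try to keep the energy
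$$\ce(v)=\int\tfrac12(\partial_tv)^2+\tfrac12|\nabla v|^2+\tfrac14v^4$$
below a large level $E$. As in the high-low method \cite{bourgain98}, the frequencies of $\Psi$ above a suitable power $N$ of $E$ can be set aside. The remaining ones have size $N^\al$, and the term $\int\partial_tv\,v^2\Psi$ gives $\ce'\lesssim N^\al\ce$. With $\log N$ in place of $N^\al$ such an argument can be closed, and this is the mechanism of \cite{gkot} and of the endpoint case of \cite{bt}. For $\al>0$ the inequality is superlinear, and we have to gain a power of $E$.

To this end we let the potential $3v^2$ act on the random wave. If $Z$ solves $\cl Z+VZ=\dot B$, then the worst term in the equation for $w=u-Z$ is $(3w^2-V)Z$. It is therefore enough to find $V$ such that $\|3w^2-V\|_{L^2}\leq E^{1/2-c}$, while $Z$ keeps the size $N^\al$. Adapted linear waves of this type were introduced by Bringmann \cite{bringmann} and Deng, Nahmod and Yue \cite{dny}. In those works the potential is independent of the frequencies on which it acts. Here it is large and depends on the whole input, which raises two difficulties.

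The first one is stability. The frequencies of $\Psi$ below some $K$, slightly smaller than $E^{1/2}$, carry an energy less than $E$ and can be left inside $w$. The higher ones evolve in a stable way if $|\partial_tV|\lesssim K^2$. So we must cut off the peaks of $w^2$ and show that little is lost, which conservation of energy alone does not guarantee. We observe that, once averaged at the scale $E^{-1/4}$, the stress-energy tensor of $w$ is essentially \emph{positive}, with a pressure comparable to $w^4$. (The fluid picture of an oscillating scalar field is familiar in cosmology \cite{turner}.) Serre's inequality for positive tensors \cite{serre1,serre2} then shows that peaks cannot persist.

The second difficulty is the dependence between $V$ and the input. We pick $V$ in a finite set of small entropy. Borell's inequality then shows that, for all $V$ at once, the input becomes typical for $V$ after a Cameron--Martin shift of small energy, and this shift is absorbed into $w$. A related use of Borell's inequality appears in rough path theory \cite{cll}.

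\subsection{Stochastic constructions}\label{sub:stoch}

An input of order $\al$ is also of any larger order, so we fix
$$\al=10^{-3}\ .$$
Finite speed of propagation will reduce everything to periodic inputs (Section \ref{sub:main}). In the two propositions below, the input and its approximations are periodic, $\T^d$ is a cubic torus of arbitrary size, and $T$ is a positive integer. Spatial frequencies are denoted by $k$, and $\Pi_{\leq N}$ is the sharp projection on $\{|k|\leq N\}$. We set $C^{-s}=B^{-s}_{\infty,\infty}$ and
$$\mathcal D_T=L^4([0,T];C^{-3/10}(\T^d))\ .$$
The Hermite polynomials are $\mathsf H_1(x;\si)=x$, $\mathsf H_2(x;\si)=x^2-\si$ and $\mathsf H_3(x;\si)=x^3-3\si x$. Given an approximation, $\Psi^n$ is the associated linear solution and $\si^n(t,x)=\EE[\Psi^n(t,x)^2]$. Likewise, $\Psi_N=\Pi_{\leq N}\Psi$ and $\si_N(t,x)=\EE[\Psi_N(t,x)^2]$.

\begin{proposition}\label{prop:wick}
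For $j=1,2,3$ and every $p<\infty$, the sequence $\mathsf H_j(\Psi^n;\si^n)$ converges in $L^p(\Omega;\mathcal D_T)$ to a limit $\Psi^{:j:}$ which does not depend on the approximation. Moreover $\si_N\lesssim N^{2\al}$, and outside an event of probability $O_p(N^{-p})$,
\begin{equation}\label{tail}
\|\Xi_j\|_{\mathcal D_T}\leq N^{-1/4}\ ,\qquad\text{where}\quad \Xi_j=\Psi^{:j:}-\mathsf H_j(\Psi_N;\si_N)\ ,\quad j=1,2,3\ .
\end{equation}
\end{proposition}

We now turn to the adapted waves. All the scales are powers of one large parameter $\La\in2^{\mathbb N}$:
\begin{equation}\label{scales}
E=\La^{128}\ ,\qquad \la=\La^{41}\ ,\qquad M=\La^{42}\ ,\qquad K=\La^{62}\ ,\qquad N=\La^{800}\ .
\end{equation}
In particular $\la=\La^9E^{1/4}$, $\la^2M=K^2$ and $N^\al=\La^{4/5}$. Let $\cv_\La$ be the set of real continuous functions $V$ on $[0,T]\times\T^d$ such that:
\begin{itemize}
\item $V$ is affine in $t$ on each interval $[i/M,(i+1)/M]$, $i\in\Z$;
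\item each $V(i/M,\cdot)$ is a trigonometric polynomial with frequencies $|k|\leq M$, whose coefficients have real and imaginary parts in $M^{-3}\Z$;
\item $\|V\|_{L^\infty}\leq C_0\la^2$ and $\|V\|_{L^\infty_tL^2_x}\leq C_0E^{1/2}$.
\end{itemize}
The constant $C_0$ depends only on the torus and is fixed in Corollary \ref{cor:net}. Clearly
\begin{equation}\label{net}
\log|\cv_\La|\lesssim M^{d+1}\log\La\ ,\qquad \|\partial_tV\|_{L^\infty}\lesssim K^2\quad(V\in\cv_\La)\ .
\end{equation}

\begin{proposition}\label{prop:adapted}
Outside an event of probability $O(\exp(-\La^{1/10}))$, the following holds. For every $V\in\cv_\La$ there is a continuous function $Z_V$ on $[0,T]\times\T^d$ such that $D_V=Z_V-\Psi_N$ belongs to $C([0,T];H^1)\cap C^1([0,T];L^2)$ and
\begin{gather}
\|\Psi_N\|_{L^\infty}+\|Z_V\|_{L^\infty}\lesssim\La^{9/10}\ ,\label{ad1}\\
\|(D_V,\partial_tD_V)(0)\|_{\ch^1}+\|\cl D_V+VZ_V\|_{L^2([0,T]\times\T^d)}\lesssim E^{1/2}\La^{-1/10}\ .\label{ad2}
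\end{gather}
The implicit constants are deterministic and do not depend on $\La$ or $V$.
\end{proposition}

\subsection{Main results}

For a time interval $I$, let
$$S(I)=C(I;H^{2/3})\cap C^1(I;H^{-1/3})\cap L^3(I;L^6)\ .$$
For an input on $\R^d$, the Wick powers are defined locally, through Proposition \ref{prop:wick} and the localisation described in Section \ref{sub:main}.

\begin{definition}
A \emph{global Wick solution} of \eqref{model} is a distribution $u=\Psi+v$ such that $\chi v\in S([0,T])$ for all $T>0$ and $\chi\in C_c^\infty(\R^d)$, and $v$ satisfies \eqref{eq-v} on $\R_+\times\R^d$.
\end{definition}

\begin{theorem}\label{thm:global}
Let $d\in\{2,3\}$ and consider an input of order $\al\leq10^{-3}$. Almost surely, for every $\phi\in\ch^1_{\mathrm{loc}}(\R^d)$, equation \eqref{model} has a unique global Wick solution $u$. For fixed $\phi$, $T$ and $\chi$, the random variable $\|\chi(u-\Psi)\|_{S([0,T])}$ has finite moments of all orders.
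\end{theorem}

\begin{theorem}\label{thm:approx}
In the same setting, fix $\phi\in\ch^1_{\mathrm{loc}}(\R^d)$ and an approximation of the input. Let $u^n$ be the solution of
$$\cl u^n+(u^n)^3-3\si^nu^n=\dot B^n\ ,\qquad(u^n,\partial_tu^n)(0)=(\phi_0+\Psi_0^n,\phi_1+\Psi_1^n)\ .$$
Then, for all $T$ and $\chi$, $\chi(u^n-\Psi^n)\to\chi(u-\Psi)$ in probability in $S([0,T])$. In particular $u^n\to u$ in probability as distributions.
\end{theorem}

\begin{remark}
Example (a) gives global solutions on the whole plane for all Hurst indices in a neighbourhood of $(\frac12,\frac12,\frac12)$. This includes indices with $H_0+H_1+H_2<\frac32$, for which $\si^n$ diverges like a power of the cut-off. By uniqueness, periodic data give periodic solutions. Example (c) with $d=3$ therefore gives almost sure global well-posedness on $\T^3$ for Gaussian data outside $\ch^{-\al}$, below the threshold of \cite{bt}. We use no stationarity, Markov property or invariant measure.
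\end{remark}

\begin{remark}
The value $10^{-3}$ has not been optimised, and the argument does not reach the full range of the local theory. Its purpose is to pass from a logarithmic divergence to a power divergence.
\end{remark}

Section \ref{sec:det} treats equation \eqref{eq-v} deterministically and deduces the two theorems from Propositions \ref{prop:wick} and \ref{prop:adapted}. These propositions are proved in Section \ref{sec:stoch}. Implicit constants may depend on $T$, $m$, the torus and the constants in \eqref{hyp}, but never on $\La$, $E$, $N$ or $V$.

\section{The auxiliary deterministic equation}\label{sec:det}

In Sections \ref{sub:prel}--\ref{sub:solve} we work on $\T^3$. A function on $\T^2$ is regarded as a function on $\T^3$ which does not depend on $x_3$. All the constructions below preserve this property, so the case $d=2$ is included.

\subsection{Preliminary results}\label{sub:prel}

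\begin{proposition}\label{prop:local}
Let $I=[t_1,t_2]\subset[0,T]$.

\noindent(i) One has $\|v\|_{S(I)}\lesssim\|(v,\partial_tv)(t_1)\|_{\ch^{2/3}}+\|\cl v\|_{L^1(I;H^{-1/3})}$.

\noindent(ii) One has
\begin{align*}
\|v_1v_2v_3\|_{L^1(I;H^{-1/3})}&\lesssim|I|^{1/3}\|v_1\|_{S(I)}\|v_2\|_{S(I)}\|v_3\|_{S(I)}\ ,\\
\|v_1v_2\,\Xi\|_{L^1(I;H^{-1/3})}&\lesssim|I|^{1/4}\|v_1\|_{S(I)}\|v_2\|_{S(I)}\|\Xi\|_{\mathcal D_T}\ .
\end{align*}

\noindent(iii) For $(\Psi^{:j:})_{j\leq3}\in\mathcal D_T^3$ and $\phi\in\ch^{2/3}$, equation \eqref{eq-v} has a unique maximal solution in $S$. Either it belongs to $S([0,T])$, or $\|v\|_{S([0,t])}\to\infty$ as $t$ increases to some $T^*\leq T$. The set of triples for which the first case occurs is open, and on this set $v\in S([0,T])$ depends continuously on the triple.
\end{proposition}

\begin{proof}
Item (i) is the Strichartz inequality for the admissible pair $(3,6)$, see \cite{gv}. It passes to the torus by finite speed of propagation, and the mass is a bounded perturbation.

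The first bound in (ii) follows from H\"older's inequality and the embeddings $L^{18/11}\subset H^{-1/3}$ and $H^{2/3}\subset L^{18/5}$. For the second one, interpolation gives $\|v\|_{W^{1/3,3}}^2\lesssim\|v\|_{H^{2/3}}\|v\|_{L^6}$, so that $S(I)\subset L^6(I;W^{1/3,3})$. By the fractional Leibniz rule, $\|v_1v_2\|_{L^2(I;H^{1/3})}\lesssim\|v_1\|_{S(I)}\|v_2\|_{S(I)}$. Finally $\|fg\|_{H^{-1/3}}\lesssim\|f\|_{H^{1/3}}\|g\|_{C^{-3/10}}$, since $\frac3{10}<\frac13$; see \cite[Chapter 4]{rs}.

The constant function $1$ belongs to $S(I)$, so (ii) covers all the terms of \eqref{eq-v}. The contraction principle gives a local solution, Lipschitz in the data, on an interval whose length depends only on their norms. Iterating yields (iii).
\end{proof}

The next result is due to Serre \cite{serre1,serre2}. The divergence of a matrix field is taken row by row.

\begin{proposition}\label{prop:serre}
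Let $A$ be a smooth compactly supported field of symmetric positive semi-definite $4\times4$ matrices on $\R^4$. Then, with an absolute constant $C$,
$$\int_{\R^4}(\det A)^{1/3}\leq C\|\Div A\|_{L^1(\R^4)}^{4/3}\ .$$
\end{proposition}

\subsection{A non-concentration estimate}

The energy controls $\int w^4$. We show that, on average in time, almost none of this integral comes from amplitudes much larger than $E^{1/4}$.

\begin{proposition}\label{prop:noncon}
Let $E\geq1$ and $0\leq t_0\leq T$. Let $w\in C([0,t_0];H^1)\cap C^1([0,t_0];L^2)$ satisfy
$$\Box w+w^3=F\ ,\qquad\ce(w)(0)\leq E\ ,\qquad\|F\|_{L^1([0,t_0];L^2)}\leq E^{1/2}\ .$$
Then $\ce(w)\leq4E$ on $[0,t_0]$, and for every $\theta\geq1$,
\begin{equation}\label{noncon}
\int_0^{t_0}\!\!\int_{\T^3}w^4\,\mathbf 1_{\{|w|>\theta^9E^{1/4}\}}\lesssim\theta^{-2}E\ .
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from $\ce(w)'=\int F\partial_tw$. The unforced equation is globally well-posed in $\ch^1$, because $H^1\subset L^6$ and the energy is conserved. We may therefore extend $w$ to $\R\times\T^3$, with $F=0$ outside $[0,t_0]$ and $\ce(w)\leq4E$ at all times.

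\smallskip
\noindent\emph{Step 1: the averaged stress-energy tensor.} Set $a=(\partial_tw,-\nabla w)$, $\eta=\mathrm{diag}(-1,1,1,1)$ and
$$Q=(\partial_tw)^2-|\nabla w|^2\ ,\qquad\Theta=a\otimes a+\big(\tfrac12Q-\tfrac14w^4\big)\eta\ .$$
The entry $e=\Theta_{00}$ is the energy density, and $|\Theta|\lesssim e$. We have the two identities
\begin{equation}\label{identities}
\Div\Theta=Fa\ ,\qquad Q=w^4+\tfrac12\Box(w^2)-wF\ .
\end{equation}
They are immediate for smooth $w$. They extend to our setting by regularisation, since $\Box w\in L^1_{\mathrm{loc}}(\R;L^2)$ and $w\in C(\R;H^1)$.

Let $\delta=E^{-1/4}$, and let $\kappa(z)=c\,e^{-\jb{z}}$ have integral one on $\R^4$. Write $\overline f$ for the space-time convolution of $f$ with $\delta^{-4}\kappa(\cdot/\delta)$, and put $P=\overline{w^4}$. Since $|\nabla\kappa|+|\nabla^2\kappa|\lesssim\kappa$,
$$\big|\tfrac12\overline{\Box(w^2)}\big|\leq C\delta^{-2}\,\overline{w^2}\leq C\delta^{-2}P^{1/2}\leq\tfrac14P+C^2E\ .$$
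With $b=C^2E+\overline{|wF|}$, the second identity in \eqref{identities} gives
$$q:=\overline Q+2b\geq\tfrac34P\ .$$
Define $A=\overline\Theta+b\,\mathrm{Id}$. As $\mathrm{Id}=2e_0\otimes e_0+\eta$, where $e_0=(1,0,0,0)$, we can write
$$A=\Sigma+p\,\eta\ ,\qquad\Sigma=\overline{a\otimes a}+2b\,e_0\otimes e_0\geq0\ ,\qquad p=\tfrac12q-\tfrac14P\ ,\qquad\tr(\eta\Sigma)=-q\ .$$
We claim that, at every point,
\begin{equation}\label{det}
A\geq0\qquad\text{and}\qquad\det A\geq(P/8)^4\ .
\end{equation}
This is an algebraic consequence of the relations above, and by continuity we may assume that $\Sigma$ is positive definite. Diagonalising the two quadratic forms simultaneously, we find a matrix $B$ with $B\eta B^{\top}=\eta$ and $B\Sigma B^{\top}=\mathrm{diag}(s_0,\dots,s_3)$, where $s_i>0$. Then $|\det B|=1$ and $B^\top\eta B=\eta$, whence $s_0-s_1-s_2-s_3=q$. Now
$$BAB^{\top}=\mathrm{diag}(s_0-p,\ s_1+p,\ s_2+p,\ s_3+p)\ .$$
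Since $p\geq P/8$ and $s_0-p\geq q-p\geq P/4$, the claim follows.

\smallskip
\noindent\emph{Step 2: higher integrability of $P$.} On any fixed bounded time interval, the $L^1$-norm of $A$ is $O(E)$. Moreover $\|w\|_{L^\infty_tL^2_x}\lesssim E^{1/4}$, so that
$$\|\Div A\|_{L^1(\R\times\T^3)}\lesssim\|Fa\|_{L^1}+\delta^{-1}\|wF\|_{L^1}\lesssim E+E^{1/4}E^{1/4}E^{1/2}\lesssim E\ .$$
View $A$ as a periodic field on $\R^4$. Multiply it by a fixed nonnegative cut-off function equal to one on $[0,T]$ times a period cell. Proposition \ref{prop:serre} and \eqref{det} then yield
\begin{equation}\label{morawetz}
\|P\|_{L^{4/3}([0,T]\times\T^3)}\lesssim E\ .
\end{equation}

\smallskip
\noindent\emph{Step 3: removing the average.} Partition $[0,T]\times\T^3$ into cells $\cq=I\times\Gamma$, where the interval $I$ and the cube $\Gamma$ have sides comparable to $\delta$. Set
$$\mu_\cq=\int_{I\times2\Gamma}\big(\delta^{-1}(e+E)+|F\partial_tw|\big)\ ,\qquad\text{so that}\qquad\sum_\cq\mu_\cq\lesssim\delta^{-1}E\ .$$
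Test the first row of $\Div\Theta=Fa$ against a spatial cut-off adapted to $\Gamma$. This bounds the variation over $I$ of the localised energy by $C\mu_\cq$. Its mean over $I$ obeys the same bound, and so $\sup_{t\in I}\int_\Gamma(e+E)\lesssim\mu_\cq$. By the Sobolev inequality on $\Gamma$ and the bound $\delta^{-2}w^2\leq w^4+E$,
$$\sup_{t\in I}\|w(t)\|^2_{L^6(\Gamma)}\lesssim\sup_{t\in I}\int_\Gamma\big(|\nabla w|^2+\delta^{-2}w^2\big)\lesssim\mu_\cq\ .$$
Let $\mu=\theta^8E^{1/4}$. The cells with $\mu_\cq\leq\mu$ contribute to \eqref{noncon} at most
$$\theta^{-18}E^{-1/2}\sum_{\mu_\cq\leq\mu}\int_\cq w^6\lesssim\theta^{-18}E^{-1/2}\,\delta\mu^2\sum_\cq\mu_\cq\lesssim\theta^{-2}E\ .$$
The union $\mathcal B$ of the other cells has volume $|\mathcal B|\lesssim\delta^4\cdot\delta^{-1}E/\mu=\theta^{-8}$. On every cell $\cq$ we have $P\gtrsim\delta^{-4}\int_\cq w^4$. Hence, by \eqref{morawetz},
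$$\int_{\mathcal B}w^4\lesssim\int_{\mathcal B}P\leq\|P\|_{L^{4/3}}|\mathcal B|^{1/4}\lesssim\theta^{-2}E\ .\qedhere$$
\end{proof}

\begin{corollary}\label{cor:net}
Let the scales be given by \eqref{scales}, and let $C_0$ be large enough. For every $w$ as in Proposition \ref{prop:noncon}, there is $V\in\cv_\La$ such that
$$\|3w^2-V\|_{L^2([0,t_0]\times\T^3)}\lesssim E^{1/2}\La^{-1}\ .$$
\end{corollary}

\begin{proof}
Extend $w$ as above and set $g=3\min(w^2,\la^2)$. By \eqref{noncon} with $\theta=\La$, the function $g$ approximates $3w^2$ to the required accuracy. Besides,
$$\|g\|_{L^\infty}\leq3\la^2\ ,\qquad\|g\|_{L^\infty_tL^2_x}\lesssim E^{1/2}\ ,\qquad\|\nabla_{t,x}g\|_{L^\infty_tL^2_x}\lesssim\la E^{1/2}\ .$$
Apply to $g$ a smooth spatial frequency cut-off supported in $\{|k|\leq M\}$. Then interpolate linearly between the times $i/M$. These operations preserve the first two bounds up to a constant, and produce an error $O(\la E^{1/2}/M)=O(E^{1/2}\La^{-1})$ in $L^\infty_tL^2_x$. Finally round the Fourier coefficients at the times $i/M$, keeping the function real. This costs $O(1)$ in $L^\infty$.
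\end{proof}

\subsection{Solving the equation globally}\label{sub:solve}

\begin{proposition}\label{prop:apriori}
There is a deterministic $\La_0$ with the following property. Let $\La\geq\La_0$. Assume that $\|\si_N\|_{L^\infty}\leq\La^2$, and that \eqref{tail} and the conclusion of Proposition \ref{prop:adapted} hold. Then, for every $\phi$ with $\|\phi\|_{\ch^1}\leq\La^{31}$, the solution of \eqref{eq-v} exists on $[0,T]$ and $\|v\|_{S([0,T])}\leq\La^{65}$.
\end{proposition}

\begin{proof}
Let $v$ be the maximal solution, and $J\subset[0,T]$ its interval of existence. With $U=v+\Psi_N$, equation \eqref{eq-v} becomes
$$\cl v+U^3-3\si_NU+3v^2\Xi_1+3v\Xi_2+\Xi_3=0\ .$$
Let $y$ solve $\cl y=-(3v^2\Xi_1+3v\Xi_2+\Xi_3)$ with zero data. By Proposition \ref{prop:local} and \eqref{tail},
\begin{equation}\label{y}
\|y\|_{S([0,t])}\lesssim\La^{-200}\big(1+\|v\|_{S([0,t])}\big)^2\ ,\qquad t\in J\ .
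\end{equation}
For $V\in\cv_\La$, define
$$w_V=v-y-D_V\ ,\qquad\mathcal R_V=\cl D_V+VZ_V\ ,\qquad\text{so that}\qquad U=w_V+Z_V+y\ .$$
Then $\cl w_V=-U^3+3\si_NU+VZ_V-\mathcal R_V$. The right-hand side belongs to $L^1([0,t];L^2)$ for $t\in J$, because $v\in L^3_tL^6_x$. Thus $w_V\in C(J;H^1)\cap C^1(J;L^2)$, and
\begin{equation}\label{F}
F_V:=\Box w_V+w_V^3=w_V^3-U^3+VZ_V+3\si_NU-mw_V-\mathcal R_V\ .
\end{equation}
By \eqref{ad1}, $\|D_V(0)\|_{L^\infty}\lesssim\La$. Together with \eqref{ad2} and the assumption on $\phi$, this gives
$$\ce(w_V)(0)\lesssim E\La^{-1/5}+\La^{124}\ .$$
Hence $\ce(w_V)(0)\leq E$ for all $V$ when $\La$ is large.

Call $t\in J$ \emph{good} if there is $V\in\cv_\La$ such that
\begin{equation}\label{good}
\|F_V\|_{L^1([0,t];L^2)}\leq E^{1/2}\qquad\text{and}\qquad\|y\|_{S([0,t])}\leq\La^{-65}\ .
\end{equation}
The good times form an interval containing $0$. It is closed in $J$, since $\cv_\La$ is finite and both norms are continuous in $t$. We show that, if $t$ is good, then $\|v\|_{S([0,t])}\leq\La^{65}$ and both inequalities in \eqref{good} are strict for some $V'\in\cv_\La$, possibly different from $V$. It will follow that every $t\in J$ is good, and Proposition \ref{prop:local}(iii) will complete the proof. All the norms below are taken on $[0,t]$, and we write $w=w_V$.

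\smallskip
\noindent\textbf{Bounds on $v$ and $y$.} By Proposition \ref{prop:noncon}, $\ce(w)\leq4E$. In particular
$$\|w\|_{S}+\|w\|_{L^\infty_tL^6_x}\lesssim E^{1/2}\ ,\qquad\|w\|_{L^\infty_tL^2_x}\lesssim E^{1/4}\ .$$
Next, $\|VZ_V\|_{L^1_tL^2_x}\lesssim E^{1/2}\La^{9/10}$, so \eqref{ad2} and Proposition \ref{prop:local}(i) give $\|D_V\|_S\lesssim E^{1/2}\La^{9/10}$. Therefore $\|v\|_S\lesssim\La^{64+9/10}$, which is at most $\La^{65}$ for large $\La$. By \eqref{y}, $\|y\|_S\lesssim\La^{-70}$. The second inequality in \eqref{good} is thus strict.

\smallskip
\noindent\textbf{Bound on the forcing.} Let $V'$ be given by Corollary \ref{cor:net} applied to $w$ on $[0,t]$. We have $w_{V'}=w+Z_V-Z_{V'}$ and $U=w+Z_V+y$. Expand \eqref{F}, written for $V'$, in powers of $w$. With $\zeta=|Z_V|+|Z_{V'}|+|y|$, we obtain the pointwise bound
$$|F_{V'}|\lesssim|V'-3w^2|\,|Z_{V'}|+w^2|y|+(|w|+\zeta)(\zeta^2+\La^2)+|\mathcal R_{V'}|\ .$$
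We estimate the four terms in $L^1_tL^2_x$. The first one is $O(E^{1/2}\La^{-1+9/10})$, by the choice of $V'$ and \eqref{ad1}. The second one is bounded by
$$\|w\|^2_{L^\infty_tL^6_x}\|y\|_{L^1_tL^6_x}\lesssim E\La^{-65}=E^{1/2}\La^{-1}\ .$$
For the third one we use $\zeta\lesssim\La+|y|$, which gives the bound
$$C\big(\La^2\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^\infty_tL^6_x}\|y\|^2_{L^3_tL^6_x}+\La^3+\|y\|^3_{L^3_tL^6_x}\big)\lesssim\La^{34}\ .$$
The last one is $O(E^{1/2}\La^{-1/10})$ by \eqref{ad2}. Altogether
$$\|F_{V'}\|_{L^1_tL^2_x}\lesssim E^{1/2}\La^{-1/10}\ .$$
The left-hand side is strictly less than $E^{1/2}$ for large $\La$, as required.
\end{proof}

\subsection{Proof of the main results}\label{sub:main}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Assume first that the input and $\phi$ are periodic, and fix an integer $T$. By Propositions \ref{prop:wick} and \ref{prop:adapted}, the hypotheses of Proposition \ref{prop:apriori} on the input fail with probability $O_p(\La^{-p})$, for every $p$. Summing over $\La\in2^{\mathbb N}$, we obtain a random $\La_*\geq\La_0$, with finite moments of all orders, such that they hold for all $\La\geq\La_*$. This variable does not depend on $\phi$. So, almost surely and for all $\phi\in\ch^1$, the solution exists on $[0,T]$ and
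\begin{equation}\label{final}
\|v\|_{S([0,T])}\lesssim\La_*^{65}+\|\phi\|_{\ch^1}^3\ .
\end{equation}

In general, fix integers $T,R\geq1$ and consider the cone $\mathcal C=\{0\leq t\leq T,\ |x|<R+T-t\}$. Multiply $\phi$, the input and its approximations by a spatial cut-off equal to one on $\{|x|\leq R+T+1\}$, and periodise on a torus large enough to contain its support. This preserves \eqref{hyp}. By finite speed of propagation, it does not change $\Psi$, $\Psi^n$ or $\si^n$ in $\mathcal C$. Proposition \ref{prop:wick} thus defines the Wick powers in $\mathcal C$, independently of the localisation, and the periodic case provides a solution of \eqref{eq-v} there.

Products are local, and the Duhamel integral in $\mathcal C$ only involves values in $\mathcal C$. Hence the estimates of Proposition \ref{prop:local} also hold for the norms of restrictions to $\mathcal C\cap\{t\in I\}$. Applied to the difference of two solutions on successive short intervals, they show that solutions with the same data coincide in $\mathcal C$. This proves uniqueness. It also shows that the solutions built for the countably many pairs $(T,R)$ patch together into a global one. The moment bounds follow from \eqref{final}.
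\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
The function $v^n=u^n-\Psi^n$ solves \eqref{eq-v} with $\mathsf H_j(\Psi^n;\si^n)$ in place of $\Psi^{:j:}$. Localise as above. By Proposition \ref{prop:wick}, these coefficients converge in probability in $\mathcal D_T$. The limit equation almost surely has a solution on $[0,T]$, so Proposition \ref{prop:local}(iii) gives $v^n\to v$ in probability in $S([0,T])$. Since $\Psi^n\to\Psi$ in $\mathcal D_T$, the last assertion follows.
\end{proof}

\section{Stochastic constructions}\label{sec:stoch}

We are now on $\T^d$, with $d\in\{2,3\}$. Since $\al<\frac12$, multiplication by $\mathbf 1_{[0,T]}$ is bounded on $H^\al(\R)$. So $f=\mathbf 1_{[0,T]}\dot B$ is well defined. By a partition of unity, the first two bounds in \eqref{hyp} hold on $\T^d$, and
\begin{equation}\label{hyp-per}
\EE|\jb{f,\psi}|^2\lesssim\sum_k\int\jb{k}^{2-d}\jb{(\tau,k)}^{2\al}|\hat\psi(\tau,k)|^2\,d\tau
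\end{equation}
for every $\psi$ such that the right-hand side is finite.

The contribution of $f$ to the $k$-th Fourier coefficient of $\Psi(t)$ is obtained by testing the $k$-th coefficient of $f$ against
$$G_{t,k}(t')=\mathbf 1_{[0,t]}(t')\,\frac{\sin((t-t')\omega_k)}{\omega_k}\ ,\qquad\omega_k=\sqrt{m+|k|^2}\ .$$
A direct computation gives, for $t\leq T$,
\begin{equation}\label{G}
\jb{k}\,|\hat G_{t,k}(\tau)|+|\partial_t\hat G_{t,k}(\tau)|\lesssim\jb{|\tau|-|k|}^{-1}\ .
\end{equation}
As $\int\jb{(\tau,k)}^{2\al}\jb{|\tau|-|k|}^{-2}d\tau\lesssim\jb{k}^{2\al}$, we deduce that, uniformly in $t\leq T$,
\begin{equation}\label{cov}
\EE|\jb{\Psi(t),\varphi}|^2\lesssim\|\varphi\|^2_{H^{\al-d/2}}\ ,\qquad\EE|\jb{\partial_t\Psi(t),\varphi}|^2\lesssim\|\varphi\|^2_{H^{\al+1-d/2}}\ .
\end{equation}
The same bounds hold for $\Psi^n$, uniformly in $n$.

\subsection{Proof of Proposition \ref{prop:wick}}

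By \eqref{cov}, $\si_N\lesssim\sum_{|k|\leq N}\jb{k}^{2\al-d}\lesssim N^{2\al}$.

Let $\mathfrak H\subset L^2(\Omega)$ be the Gaussian Hilbert space generated by the input and its approximation. Let $I_j:\mathfrak H^{\otimes j}\to L^2(\Omega)$ be the Wick product map. It is bounded and takes values in the $j$-th chaos, where all the $L^p$-norms are equivalent (see \cite{janson}). By \eqref{cov}, the maps
$$J_t\varphi=\jb{\Psi(t),\varphi}\ ,\qquad J^n_t\varphi=\jb{\Psi^n(t),\varphi}$$
are uniformly bounded from $H^{\al-d/2}$ to $\mathfrak H$. By Definition \ref{def:input} and density, $J^n_t\to J_t$ strongly.

Put $s=0.29$ and $\varphi_x=\jb{\nabla}^{-s}\delta_x$. Let $\Phi_x$ be the distribution on $(\T^d)^j$ obtained by placing $\varphi_x$ on the diagonal. Its Fourier coefficients have modulus $c\jb{k_1+\dots+k_j}^{-s}$. For $j\leq3$ and $N\geq1$,
\begin{equation}\label{sum}
\sum_{\max|k_i|>N}\jb{k_1+\dots+k_j}^{-2s}\prod_{i=1}^j\jb{k_i}^{2\al-d}\lesssim N^{6\al-2s}\ .
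\end{equation}
Indeed, suppose that the largest frequency has dyadic size $N'$. The sum over that frequency is $O(N'^{\,2\al-2s})$, and each other sum is $O(N'^{\,2\al})$. In particular $\Phi_x$ is bounded in $(H^{\al-d/2})^{\otimes j}$, uniformly in $x$.

We have
\begin{align*}
\jb{\nabla}^{-s}\mathsf H_j(\Psi^n;\si^n)(t,x)&=I_j\big((J^n_t)^{\otimes j}\Phi_x\big)\ ,\\
\jb{\nabla}^{-s}\mathsf H_j(\Psi_N;\si_N)(t,x)&=I_j\big((J_t\Pi_{\leq N})^{\otimes j}\Phi_x\big)\ .
\end{align*}
Tensor powers preserve bounded strong convergence. So both expressions are bounded in $L^2(\Omega)$ uniformly in $(t,x)$, and both converge to $I_j(J_t^{\otimes j}\Phi_x)$. By equivalence of moments and dominated convergence, they converge in $L^p(\Omega\times[0,T]\times\T^d)$ for every finite $p$. For large $p$ one has $W^{-s,p}\subset C^{-3/10}$, which proves the first assertion.

In the same way, \eqref{sum} gives $\|\Xi_j\|_{L^p(\Omega;\mathcal D_T)}\lesssim_pN^{3\al-s}$. Since $s-3\al>\frac14$, Markov's inequality yields \eqref{tail}.\qed

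\subsection{Proof of Proposition \ref{prop:adapted}}

We may assume that $\La$ is large. We rely on two classical facts, for which we refer to \cite{borell,ledoux}.

\smallskip

\noindent(G1) Say that a centered Gaussian field $X$ on $[0,T]\times\T^d$ has \emph{size} $\varsigma$ if
$$\|X(z)\|_{L^2(\Omega)}\lesssim\varsigma N^\al\log N\ ,\qquad\|X(z)-X(z')\|_{L^2(\Omega)}\lesssim\varsigma N^3|z-z'|\ .$$
Dudley's bound gives $\EE\|X\|_{L^\infty}\lesssim\varsigma N^\al(\log N)^{3/2}$. Since $N^\al=\La^{4/5}$, Gaussian concentration then gives
$$\PP\big(\|X\|_{L^\infty}>\varsigma\La^{9/10}\big)\leq\exp(-\La^{1/10})\ .$$

\noindent(G2) Let $\mathbf x$ be a centered Gaussian variable in a separable Banach space, and let $\ck=\{\EE[\gamma\mathbf x]:\|\gamma\|_{L^2(\Omega)}\leq1\}$ be its Cameron--Martin unit ball, which is compact. The standard deviation of a continuous linear functional of $\mathbf x$ is the supremum of this functional on $\ck$. If $\mathcal A$ is closed and $\PP(\mathbf x\in\mathcal A)\geq\frac12$, then Borell's inequality states that
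$$\PP(\mathbf x\notin\mathcal A+r\ck)\leq e^{-r^2/2}\ ,\qquad r\geq0\ .$$

\subsubsection{Removing the roughness in time}
Let $f^\flat$ be the image of $f$ under the Fourier multiplier $\mathbf 1_{\{|k|\leq N,\ ||\tau|-|k||\leq\La^2\}}$. This is a smooth Gaussian field. Write $\Psi_N=\Psi^\flat+\Psi^\sharp$, where $\cl\Psi^\flat=f^\flat$ and $\Psi^\flat$ has initial data $\Pi_{\leq N}(\Psi_0,\Psi_1)$. By \eqref{hyp-per} and \eqref{G},
\begin{align*}
\EE|\Psi^\sharp(z)|^2&\lesssim\sum_{|k|\leq N}\jb{k}^{-d}\int_{||\tau|-|k||>\La^2}\frac{\jb{(\tau,k)}^{2\al}}{\jb{|\tau|-|k|}^2}\,d\tau\lesssim\La^{-2}N^{2\al}\log N\ ,\\
\EE|\Pi_{\leq K}f^\flat(z)|^2&\lesssim\sum_{|k|\leq K}\jb{k}^{2-d}\La^2N^{2\al}\lesssim K^2\La^2N^{2\al}\ .
\end{align*}
A space or time derivative costs at most a factor $CN$ in the standard deviations. Thus $\Psi^\sharp$ has size $\La^{-1}$, and $\Pi_{\leq K}f^\flat$ has size $K\La=E^{1/2}\La^{-1}$. By \eqref{cov}, $\Psi_N$ has size $1$, while $\Pi_{\leq K}\Psi_0$, $\nabla\Pi_{\leq K}\Psi_0$ and $\Pi_{\leq K}\Psi_1$ have size $K$. So, outside an event of probability $O(\exp(-\La^{1/10}))$,
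\begin{equation}\label{low}
\begin{gathered}
\|\Psi_N\|_{L^\infty}\leq\La^{9/10}\ ,\qquad\|\Psi^\sharp\|_{L^\infty}\leq\La^{-1/10}\ ,\\
\|\Pi_{\leq K}(\Psi_0,\Psi_1)\|_{\ch^1}+\|\Pi_{\leq K}f^\flat\|_{L^2([0,T]\times\T^d)}\lesssim E^{1/2}\La^{-1/10}\ .
\end{gathered}
\end{equation}

\subsubsection{Adapted waves for a fixed potential}
For $0\leq j<\log_2(N/K)$, set $N_j=2^jK$, and let $\Pi_j$ be the projection on $\{N_j<|k|\leq2N_j\}$. Let $\Pi_j^\partial$ be the projection on those frequencies of this block for which $|k|\leq N_j+M$ or $|k|>2N_j-M$. There are $O(MN_j^{d-1})$ of them. Consider the Gaussian variable
$$\mathbf x=(\Pi_{\leq N}-\Pi_{\leq K})(\Psi_0,\Psi_1,f^\flat)\ \in\ \mathbb B=\ch^1\times L^2([0,T]\times\T^d)\ ,$$
with Cameron--Martin unit ball $\ck$. By duality, \eqref{hyp} and \eqref{hyp-per} imply
\begin{equation}\label{CM}
\|\Pi_j\mathbf h\|_{\mathbb B}\lesssim N^\al N_j^{1-d/2}\ ,\qquad\|\mathbf h\|_{\mathbb B}\lesssim N^\al K^{1-d/2}\qquad(\mathbf h\in\ck)\ .
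\end{equation}
Here we used that $\jb{(\tau,k)}\lesssim N$ on the spectrum of $f^\flat$.

Fix $V\in\cv_\La$. For $\mathbf h=(h_0,h_1,h)\in\mathbb B$, let $Y_j=Y_j[\mathbf h]$ be the solution of the finite-dimensional linear system
$$\cl Y_j+\Pi_j(VY_j)=\Pi_jh\ ,\qquad(Y_j,\partial_tY_j)(0)=\Pi_j(h_0,h_1)\ ,\qquad Y_j=\Pi_jY_j\ .$$
Since $\|V\|_{L^\infty}\leq C_0\la^2\ll K^2$, the quantity
$$\ce_j=\int(\partial_tY_j)^2+|\nabla Y_j|^2+(m+V)Y_j^2$$
is comparable to $\|\nabla_{t,x}Y_j\|_{L^2}^2$. By \eqref{net} and $N_j\geq K$,
$$\ce_j'=\int\partial_tV\,Y_j^2+2\int\partial_tY_j\,\Pi_jh\lesssim\ce_j+\|\Pi_jh(t)\|_{L^2}^2\ .$$
Gronwall's lemma and \eqref{CM} give, for $\mathbf h\in\ck$ and $t\leq T$,
$$N_j\|Y_j(t)\|_{L^2}+\|\partial_tY_j(t)\|_{L^2}\lesssim N^\al N_j^{1-d/2}\ .$$
By the Cauchy--Schwarz inequality in frequency, it follows that
$$|Y_j|\lesssim N^\al\ ,\qquad|\Pi_j^\partial Y_j|\lesssim(M/N_j)^{1/2}N^\al\leq\La^{-10}N^\al\ ,$$
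and that the first derivatives of these two functions are $O(N^{1+\al})$. By (G2), the field $\sum_jY_j[\mathbf x]$ therefore has size $1$, and each $\Pi_j^\partial Y_j[\mathbf x]$ has size $\La^{-10}$, uniformly in $V$. By (G1), the closed set
$$\mathcal A_V=\Big\{\mathbf h\in\mathbb B:\ \Big\|\sum_jY_j[\mathbf h]\Big\|_{L^\infty}\leq\La^{9/10}\ ,\ \ \sum_j\big\|\Pi_j^\partial Y_j[\mathbf h]\big\|_{L^\infty}\leq\La^{-1}\Big\}$$
satisfies $\PP(\mathbf x\in\mathcal A_V)\geq\frac12$.

\subsubsection{All the potentials at once}
Set $r^2=2\log|\cv_\La|+2\La$. By Borell's inequality and a union bound, outside an event of probability $e^{-\La}$ we have
$$\mathbf x\in\mathcal A_V+r\ck\qquad\text{for every }V\in\cv_\La\ .$$
Assume that this holds, together with \eqref{low}, and fix $V$. Write $\mathbf x=\mathbf x'+\mathbf h$, with $\mathbf x'\in\mathcal A_V$ and $\mathbf h=(h_0,h_1,h)\in r\ck$. By \eqref{net} and \eqref{CM},
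\begin{equation}\label{shift}
\|\mathbf h\|_{\mathbb B}\lesssim M^{(d+1)/2}(\log\La)^{1/2}N^\al K^{1-d/2}\lesssim E^{1/2}\La^{-1/10}\ .
\end{equation}
Indeed, $M^{(d+1)/2}K^{1-d/2}$ equals $\La^{63}$ if $d=2$ and $\La^{53}$ if $d=3$, whereas $E^{1/2}=\La^{64}$.

Now set $Y_j=Y_j[\mathbf x']$ and define
$$Z_V=\sum_jY_j+\Psi^\sharp\ ,\qquad\text{so that}\qquad D_V=\sum_jY_j-\Psi^\flat\ .$$
Then $D_V$ has the stated regularity, and \eqref{ad1} follows from \eqref{low} and the definition of $\mathcal A_V$. The equations for $Y_j$ and $\Psi^\flat$ give
\begin{gather*}
(D_V,\partial_tD_V)(0)=-\Pi_{\leq K}(\Psi_0,\Psi_1)-(h_0,h_1)\ ,\\
\cl D_V+VZ_V=\sum_j(1-\Pi_j)(VY_j)+V\Psi^\sharp-h-\Pi_{\leq K}f^\flat\ .
\end{gather*}
Recall that $\|V\|_{L^\infty_tL^2_x}\lesssim E^{1/2}$. By \eqref{low} and \eqref{shift}, every term except the sum over $j$ is $O(E^{1/2}\La^{-1/10})$ in the relevant norm. Finally, $V$ has spatial frequencies $|k|\leq M$, so $(1-\Pi_j)(VY_j)=(1-\Pi_j)(V\Pi_j^\partial Y_j)$. Consequently
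$$\Big\|\sum_j(1-\Pi_j)(VY_j)\Big\|_{L^\infty_tL^2_x}\leq\|V\|_{L^\infty_tL^2_x}\sum_j\|\Pi_j^\partial Y_j\|_{L^\infty}\lesssim E^{1/2}\La^{-1}\ .$$
This proves \eqref{ad2}.\qed

\end{document}
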